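\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\di}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability of weakly anisotropic galaxies]{Linear stability of weakly anisotropic galaxies under non-radial perturbations}
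\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spherical steady states of the gravitational Vlasov--Poisson system that depend on both energy and angular momentum. We prove that those which are close, in a strong norm, to an isotropic polytrope with exponent $1<k<7/2$ are linearly stable, with no symmetry imposed on the perturbation. Although the energy is indefinite, dynamically accessible perturbations remain bounded for all times, up to a Galilean drift.
\end{abstract}

\section{Introduction}

This paper concerns spherical galaxies whose velocity distribution is not isotropic. By Antonov's theorem, a steady state that is a decreasing function of the energy is linearly stable under all perturbations. We ask whether this survives a small dependence on angular momentum, and we prove two results.

The first, Theorem~\ref{thm:stab}, says that it does, provided the orbits of the isotropic state satisfy Kolmogorov's twist condition. Its main ingredient is a bound on a Birman--Schwinger operator inside the continuous spectrum, uniform in the degree of the spherical harmonics.

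\medskip

The second, Theorem~\ref{thm:twist}, is a statement in classical mechanics. It verifies the twist condition for all polytropes with exponent $1<k<7/2$, so that for these the stability result is unconditional.

\medskip

The gravitational Vlasov--Poisson system for a density $f(t,x,v)\ge0$, with $x,v\in\R^3$, reads
\[
\partial_t f+v\cdot\nabla_x f-\nabla U_f\cdot\nabla_v f=0,\qquad U_f=-|\cdot|^{-1}*\rho_f,\qquad \rho_f=\int f\di v .
\]
We consider steady states $f_0=F(E,L)$, where $E=|v|^2/2+U(x)$, $L=|x\times v|$, and $U$ equals $U_{f_0}$ up to a constant. They are called \emph{isotropic} if $F$ does not depend on $L$.

When $\partial_EF<0$, two cases are well understood. Isotropic states are stable under all perturbations, both linearly \cite{Antonov,DFB,KS} and nonlinearly \cite{LMR12}. Anisotropic states are stable under radial perturbations \cite{DFB,KS,LMR11}, and linearly stable under the special class of ``preserving'' perturbations \cite{PA}. In each case the energy is positive on the perturbations considered.

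For anisotropic states and general perturbations this positivity is lost, and \cite{LMR12} leaves the search for stability criteria as an open problem. Stability was claimed in \cite{GDB} under monotonicity assumptions on $F$, but see \cite{PA} for a criticism of the argument. Indeed, computations show that strongly anisotropic models are unstable \cite{PS,MA,BGH,MZ}. Formal analysis indicates that models which are unbounded at $L=0$ are unstable however weak their anisotropy \cite{PP,PPS}. For regular models, the numerical evidence points to a positive stability threshold \cite{MZ,PPS}. The exact stability results that we know of concern singular models, such as the homogeneous sphere of circular orbits \cite{MFE,FP}. To our knowledge, no continuous, self-gravitating, anisotropic steady state has been proved to be linearly stable under all perturbations.

\medskip

Our starting point is the paper of Moreno, Rioseco and Van Den Bosch \cite{MRV} on isotropic states, which builds on \cite{Mathur,HRS,Kunze}. They factor the self-interaction through the gravitational potential and bound it in each spherical harmonic. They then decide whether the Birman--Schwinger operator stays bounded at the edge of the essential spectrum, by estimating it orbit by orbit in action-angle variables. We carry out such an estimate at the resonances inside the essential spectrum of the non-radial problem. Resolvent estimates for radial perturbations around a point mass appear in \cite{HS}, and linear stability without monotonicity was recently obtained for a one-dimensional model in \cite{BGHP}.

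\subsection{The linearized equation}

We normalize $U(0)=0$ and fix an isotropic reference state $\phi(E)$.

\begin{assumption}\label{ass:profile}
We have $\phi(E)=(E_0-E)_+^kA_0(E)$ with $E_0>0$, $k>1$ and $A_0\in C^3([0,E_0])$. Both $A_0$ and $kA_0-(E_0-E)A_0'$ are positive on $[0,E_0]$. The corresponding steady state has finite radius $R_0$.
\end{assumption}

The polytropes $A_0=1$ satisfy this for $1<k<7/2$, see \cite{Chandra}. We study the anisotropic profiles
\begin{equation}\label{eq:F}
F(E,L)=(E_0-E-\lambda L^2)_+^k\,A(E,L^2),\qquad \eps:=\lambda+\norm{A-A_0}_{C^3},
\end{equation}
where $\lambda\ge0$ and the norm is taken on $[0,E_0]\times[0,2E_0(R_0+1)^2]$. For small $\eps$ they define steady states $f_0$ of class $C^1$ with compact support (Lemma~\ref{lem:steady}). On $\Omega=\{f_0>0\}$, put
\[
p=-\partial_EF>0,\qquad \beta=\partial_LF/\partial_EF .
\]
Let $\cL=v\cdot\nabla_x-\nabla U\cdot\nabla_v$ and $\cJ=\nabla_vL\cdot\nabla_x-\nabla_xL\cdot\nabla_v$. These vector fields commute, and $\cJ$ rotates each orbit within its plane. The linearized equation is
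\begin{equation}\label{eq:lin}
\partial_tg+\cL g=\nabla U_g\cdot\nabla_vf_0=-p\,(\cL+\beta\cJ)U_g .
\end{equation}
We study it in Antonov's space, the Hilbert space with norm
\[
\norm g_*^2=\int_\Omega |g|^2p^{-1}\di x\di v .
\]

Let $\Pi$ be the average over the two-dimensional tori swept out by the flows of $\cL$ and $\cJ$. We call $g$ \emph{admissible} if $\Pi g=0$. All dynamically accessible perturbations $g=\{f_0,h\}=\pm p(\cL+\beta\cJ)h$ are admissible.

\subsection{Classical mechanics and the twist condition}

We regard $U$ as a function of $s=|x|^2/2$, and $U',U''$ are derivatives in $s$. Write $Q=L^2$ and $w(s)=E-U(s)$. Along an orbit,
\[
\dot s^2=P(s):=4s\,w(s)-Q,\qquad P''=-2\kappa^2,\qquad \kappa^2:=4U'+2sU''=4\pi\rho+U',
\]
where $\rho=\rho_{f_0}$. Thus $P$ is strictly concave, and $s$ oscillates between its zeros $s_-\le s_+$. The radial period, and the angle swept during one period, are
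\[
T=2\int_{s_-}^{s_+}\frac{\di s}{\sqrt P},\qquad \Phi=L\int_{s_-}^{s_+}\frac{\di s}{s\sqrt P}.
\]
The frequencies of the orbit are $\omega_r=2\pi/T$ and $\omega_\varphi=\Phi/T$. The orbits of interest are labelled by the compact set
\[
\cD=\{(E,L):0\le E\le E_0,\ 0\le L\le L_{\max}(E)\},
\]
where $L_{\max}(E)$ is the angular momentum of the circular orbit. We shall see that $T$ and $\Phi$ are $C^1$ up to the boundary of $\cD$ and that $\partial_E\Phi=-\partial_LT$. The Jacobian of $(\omega_r,\omega_\varphi)$ is therefore $-2\pi T^{-3}$ times the following quantity.

\begin{assumption}[Twist]\label{ass:twist}
For the isotropic state $\phi(E)$,
\[
\partial_ET\,\partial_L\Phi+(\partial_LT)^2\neq0\quad\text{on }\cD .
\]
\end{assumption}

\subsection{Main results}

\begin{theorem}\label{thm:stab}
Under Assumptions~\ref{ass:profile} and~\ref{ass:twist}, there are $\eps_0>0$ and $C$ such that the following holds for every steady state \eqref{eq:F} with $\eps\le\eps_0$.
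\begin{enumerate}
\item Every solution of \eqref{eq:lin} with admissible initial datum satisfies
\[
\sup_{t\in\R}\norm{g(t)-t\,a\cdot\nabla_xf_0}_*\le C\norm{g(0)}_*,\qquad a=-\frac{\int v\,g(0)\di x\di v}{\int f_0\di x\di v}.
\]
\item Every solution satisfies $\norm{g(t)}_*\le C(1+t^2)\norm{g(0)}_*$. In particular, the spectrum of the linearized operator is purely imaginary.
\end{enumerate}
\end{theorem}

The drift in (1) is forced by Galilean invariance, and it vanishes if the perturbation carries no momentum.

For the isotropic state, the density is a function $\rho=\cR_0(y)$ of $y=E_0-U$. We set $\iota=\cR_0/\cR_0'$.

\begin{theorem}\label{thm:twist}
Suppose that Assumption~\ref{ass:profile} holds and that
\begin{equation}\label{eq:iota}
\tfrac15\le\iota'(y)\le\iota(y)/y\qquad\text{for }0<y\le E_0 .
\end{equation}
Then $\partial_L\Phi>0$ on $\cD$, and Assumption~\ref{ass:twist} holds.
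\end{theorem}

For a polytrope $\iota=y/(k+3/2)$, so \eqref{eq:iota} holds when $k<7/2$.

\begin{corollary}
Let $1<k<7/2$. The conclusions of Theorem~\ref{thm:stab} hold for all steady states \eqref{eq:F} sufficiently close to the polytrope $(E_0-E)_+^k$. They hold in particular for the models of Osipkov--Merritt type and of Michie type,
\[
(E_0-E-\lambda L^2)_+^k\qquad\text{and}\qquad (E_0-E)_+^k\,e^{-\sigma L^2},
\]
when $\lambda\ge0$ and $|\sigma|$ are small enough.
\end{corollary}

The second family includes both radial ($\sigma>0$) and tangential ($\sigma<0$) anisotropy.

\begin{remark}
Theorem~\ref{thm:stab} is not a consequence of energy conservation. In action-angle variables, the second variation of the energy gives the Fourier mode $(j,m)$ the weight $\nu/(\nu+\beta m)$, where $\nu=j\omega_r+m\omega_\varphi$. By the twist condition, every open set where $\beta\ne0$ is crossed by a resonance $\nu=0$ with $m\neq0$. The weight is negative on one side of it. So there are infinitely many directions of negative energy, however small the anisotropy; compare \cite{MP}. We show that they exchange only a small amount of energy with the rest of the system.
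\end{remark}

Our results are linear, and we do not compute $\eps_0$. The proof uses that $p$ vanishes at $E=E_0$, so it does not cover $k\le1$, which includes King's model.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} constructs the steady states and the operators and proves Antonov's bounds. Section~\ref{sec:BS} contains the estimate for the Birman--Schwinger operator. We use it in Section~\ref{sec:time} to prove Theorem~\ref{thm:stab}. Section~\ref{sec:poly} is devoted to Theorem~\ref{thm:twist}.

Throughout, $\eps$ is small, and the positive constants $c$, $C$ and those implicit in $\lesssim$ depend only on $\phi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Steady states and frequencies}

Put $s_1=(R_0+1)^2/2$ and $\rho_p=\int p\di v$.

\begin{lemma}\label{lem:steady}
For small $\eps$, \eqref{eq:F} defines a steady state with $U(0)=0$, supported in $\{s<s_1\}$. On $[0,s_1]$, $U$ is bounded in $C^{3,1/2}$ and $\kappa^2$ in $C^{2,1/2}$, and we have $U'\ge c$ and $U''\le-c$. As $\eps\to0$, the functions $U$, $\kappa^2$ and $\rho_p$ converge to their isotropic counterparts in $C^3$, $C^2$ and $C^0$, respectively.
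\end{lemma}

\begin{proof}
Rescale the radial velocity by $\sqrt{2y}$ and the tangential velocity by $\sqrt{2y/(1+4\lambda s)}$, where $y=E_0-U$. This gives
\[
\int F\di v=\cR(y,s)=y_+^{k+3/2}\widetilde A(y,s),
\]
where $\widetilde A$ is positive, of class $C^3$, and converges in $C^3$ as $\eps\to0$. Since $k>1$, $\cR\to\cR_0$ in $C^{2,1/2}$. Also $\rho_p=\partial_y\cR$. Poisson's equation $3U'+2sU''=4\pi\rho$ becomes
\begin{equation}\label{eq:volterra}
U'(s)=2\pi\int_0^1\tau^{1/2}\,\cR\bigl(E_0-U(\tau s),\tau s\bigr)\di\tau,\qquad U(0)=0 .
\end{equation}
This Volterra equation has a bounded Lipschitz nonlinearity. It has a unique solution on $[0,s_1]$, which depends continuously on $\cR$. The bounds follow by bootstrapping in \eqref{eq:volterra}, and the convergence by compactness.

For $\eps=0$ the density is strictly decreasing on its support, so \eqref{eq:volterra} gives $U'>0$ and $U''<0$. Moreover $U(s_1)>E_0$. These inequalities persist for small $\eps$, and we continue $U$ as a vacuum solution for $s>s_1$.
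\end{proof}

With $\zeta=E_0-E-\lambda L^2$, we have
\[
p=\zeta_+^{k-1}(kA-\zeta\,\partial_EA),\qquad \beta=2L\,\frac{\lambda kA-\zeta\,\partial_QA}{kA-\zeta\,\partial_EA}.
\]
Hence $p$ is H\"older continuous on $\cD$ and vanishes at $E=E_0$, while
\begin{equation}\label{eq:beta}
\norm\beta_{C^{0,1}(\cD)}\lesssim\eps .
\end{equation}

The circular orbit at $s$ has $E=U+sU'$, $L=2s\sqrt{U'}$ and $\omega_\varphi=\sqrt{U'}$. Along these orbits,
\begin{equation}\label{eq:circ}
\frac{\mathrm dL_{\max}}{\mathrm dE}=\frac1{\sqrt{U'}},\qquad \frac{\mathrm d\omega_\varphi}{\mathrm dL}=\frac{U''}{\kappa^2}\le-c .
\end{equation}
So the coordinates $(L,\,L_{\max}(E)-L)$ identify $\cD$ with a triangle, by a $C^2$ diffeomorphism with uniform bounds. Its sides consist of the radial orbits, the circular orbits, and the orbits with $E=E_0$.

For a function $h$ of $s$, define
\[
I_h(E,Q)=\int_{s_-}^{s_+}\frac{h\di s}{\sqrt P},\qquad \Lambda[h]=-\partial_QI_h .
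\]
We also put $\bar s=(s_++s_-)/2$ and $d=(s_+-s_-)/2$. For $n=(j,m)\in\Z^2$, we write $\nu_n=j\omega_r+m\omega_\varphi$.

\begin{lemma}\label{lem:freq}
The functions $\bar s$ and $d^2$ are Lipschitz on $\cD$, and $\Lambda[h]\in C^{0,1/4}(\cD)$ for $h\in C^{2,1/2}$. We have
\begin{equation}\label{eq:derivs}
\partial_ET=8\Lambda[s],\qquad \partial_LT=-\partial_E\Phi=-4L\Lambda[1],\qquad \partial_L\Phi=-8\Lambda[w],
\end{equation}
so $\omega_r$ and $\omega_\varphi$ belong to $C^{1,1/4}(\cD)$. All bounds are uniform in $\eps$, and $c\le T\le C$. Furthermore,
\begin{equation}\label{eq:gap}
|\nu_n|\ge c\quad\text{on }\cD\text{ if }m=\pm1,
\end{equation}
and, under Assumption~\ref{ass:twist},
\begin{equation}\label{eq:grad}
|\nabla\nu_n|\ge c|n|\quad\text{on }\cD .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=4sU$, so that $P=4Es-Q-Y$ and $Y''=2\kappa^2$. In terms of divided differences, the orbits are parametrized by $0\le s_-\le s_+$ through
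\begin{equation}\label{eq:EQ}
4E=Y[s_-,s_+],\qquad Q=4s_-s_+U[s_-,s_+] .
\end{equation}
Moreover $P=(s-s_-)(s_+-s)D(s)$ with $D(s)=Y[s_-,s,s_+]$. By the Hermite--Genocchi formula, $D$ is an average of $\kappa^2$. Thus $c\le D\le C$, and $D$ is $C^{2,1/2}$ in its three arguments. With $s=\bar s+d\cos\vartheta$,
\[
I_h=\int_0^\pi h(s)D(s)^{-1/2}\di\vartheta .
\]
In particular $c\le T\le C$.

The functions $E$, $Q$ and $I_h$ are $C^{2,1/2}$ in $(\bar s,d)$ and even in $d$. For any such function $\Psi$, the derivative
\[
\partial_{d^2}\Psi=\tfrac12\int_0^1\partial_d^2\Psi(\bar s,\tau d)\di\tau
\]
is $C^{0,1/2}$ in $(\bar s,d)$. Differentiating $P(s_\pm)=0$ shows that the Jacobian of $(\bar s,d^2)\mapsto(E,Q)$ has modulus $D(s_-)D(s_+)/2\ge c$. Hence $\Lambda[h]$ is $C^{0,1/2}$ in $(\bar s,d)$, and $\bar s,d^2$ have bounded derivatives in $(E,L)$. As the triangle is convex, they are Lipschitz on $\cD$, and $\Lambda[h]\in C^{0,1/4}(\cD)$.

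The mixed derivatives of $\int h\sqrt P\di s$ agree, which gives $\partial_EI_h=4\Lambda[sh]$. The action $\mathsf A=\int\sqrt P\,s^{-1}\di s$ satisfies $\partial_E\mathsf A=T=2I_1$, $\partial_L\mathsf A=-\Phi$ and $\mathsf A+L\Phi=4I_w$. These identities imply \eqref{eq:derivs}.

As functions of $(\bar s,d)$, the right-hand sides of \eqref{eq:derivs} and \eqref{eq:EQ} converge uniformly when $\eps\to0$. Therefore the twist condition persists, and \eqref{eq:grad} follows.

For \eqref{eq:gap}, write
\[
\Phi=2\sqrt{U[s_-,s_+]}\int_0^\pi\frac{\sqrt{s_-s_+}}{s}\,D(s)^{-1/2}\di\vartheta .
\]
The weight $\sqrt{s_-s_+}/s$ has integral $\pi$. So $\Phi\ge c$, and $\Phi$ converges uniformly as $\eps\to0$. It remains to recall the classical fact that $\Phi<2\pi$ on $\cD$.

As $s_-\to0$, the weight concentrates at $s=0$, where $D=4U[0,s_+]$. Thus $\Phi=\pi$ for $L=0$. On circular orbits, $\Phi=2\pi\sqrt{U'}/\kappa<2\pi$. On the other orbits, let $\varphi$ be the polar angle and $r=|x|$. By Binet's equation, $z=\partial_\varphi(1/r)$ solves
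\[
\partial_\varphi^2z+(1+4\pi\rho r^4/L^2)z=0 .
\]
Its consecutive zeros are $\Phi/2$ apart, and $\Phi/2<\pi$ by Sturm comparison.
\end{proof}

\subsection{The operators}

Let $\cH=L^2(\Omega)$, and let $\cX=\dot H^1(\R^3)$ with $\norm\psi^2=(4\pi)^{-1}\int|\nabla\psi|^2$. Both spaces are complex. As in \cite{MRV}, we factor the interaction. Define the compact operators
\[
V:\cX\to\cH,\quad V\psi=\sqrt p\,\psi,\qquad\text{and}\qquad K=VV^* .
\]
If $u=g/\sqrt p$, then $\norm u=\norm g_*$ and $V^*u=-U_g$. With the commuting self-adjoint operators $N=-i\cL$ and $M=-i\beta\cJ$, equation \eqref{eq:lin} becomes
\begin{equation}\label{eq:u}
i\partial_tu=Nu-(N+M)Ku .
\end{equation}
The operator $(N+M)V\psi=-i\sqrt p\,(v+\beta\nabla_vL)\cdot\nabla\psi$ is bounded from $\cX$ to $\cH$. Hence \eqref{eq:u} generates a strongly continuous group. Since $\Pi(N+M)=\Pi N=0$, the quantity $\Pi u$ is constant in time. We write $V_\perp=(1-\Pi)V$.

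All these operators commute with rotations. We denote by $\cH_\ell$ and $\cX_\ell$ the isotypic subspaces of degree $\ell$. If $Y$ is a normalized spherical harmonic of degree $\ell$ and $\psi=h(r)Y$, then
\[
4\pi\norm\psi^2=\norm h_\ell^2:=\int_0^\infty\bigl(r^2|\partial_rh|^2+\ell(\ell+1)|h|^2\bigr)\di r .
\]

We now diagonalize $N$ and $M$, following \cite{PS}. For given $(E,L)$, let $(r(t),\varphi(t))$ be the orbit in the horizontal plane with $\dot\varphi>0$ that starts at its apocentre with $\varphi(0)=0$. The function $\tilde\varphi=\varphi-\omega_\varphi t$ is $T$-periodic. Almost every point of phase space is obtained in a unique way by applying a rotation $O\in SO(3)$ to the point with polar coordinates $(r(t),\tilde\varphi(t))$ and velocity components $(\dot r(t),L/r(t))$, where $0\le t<T$. With $\theta=\omega_rt$ and normalized Haar measure,
\[
\di x\di v=4\pi\,LT\di E\di L\di\theta\di O .
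\]

Let $R_\alpha$ be the rotation by $\alpha$ about the vertical axis. The flow of $\cJ$ is $O\mapsto OR_\alpha$, and the flow of $\cL$ is $(\theta,O)\mapsto(\theta+\omega_rt,OR_{\omega_\varphi t})$. Decompose functions into Fourier modes $e^{ij\theta}e^{im\alpha}$. On the mode $n=(j,m)$,
\[
N=\nu_n,\qquad M=\beta m,
\]
and $\Pi$ is the projection on $n=0$. By the Peter--Weyl theorem, only $|m|\le\ell$ occurs in $\cH_\ell$. In particular, $\norm{M|_{\cH_\ell}}\lesssim\eps\ell$.

A \emph{multiplier} is an operator $\Theta$ that acts on the mode $n$ as multiplication by a function $\Theta_n(E,L)$. To compute its quadratic form we use the addition theorem,
\[
\int\overline{Y(Oa)}\,\widetilde Y(Ob)\di O=\frac{\ip Y{\widetilde Y}}{4\pi}P_\ell(a\cdot b),\qquad P_\ell(\cos\alpha)=\sum_{|m|\le\ell}c_{\ell m}e^{im\alpha} .
\]
Here $c_{\ell m}=4^{-\ell}\binom{\ell+m}{(\ell+m)/2}\binom{\ell-m}{(\ell-m)/2}$ if $\ell-m$ is even, and $c_{\ell m}=0$ otherwise. For $\psi=h(r)Y$, we obtain
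\begin{align}
\ip{V\psi}{\Theta V\psi}&=2\pi\sum_nc_{\ell m}\int_\cD\Theta_n\,p\,LT\,|W_n|^2\di E\di L,\label{eq:form}\\
W_n(E,L)&=\frac1T\int_0^Th(r(t))\,e^{i(m\varphi(t)-\nu_nt)}\di t .\notag
\end{align}
There are no cross terms between orthogonal harmonics. Since $\sum_mc_{\ell m}=1$, and $c_{\ell m}\lesssim1/\ell$ for $|m|\le\ell/2$, we have for $\ell\ge1$
\begin{equation}\label{eq:clm}
\sum_mc_{\ell m}(1+|m|)^{-1/4}\lesssim\ell^{-1/4} .
\end{equation}

The next proposition collects versions of Antonov's bounds \cite{Antonov,KS,LMR11,MRV}. We prove it because we need uniform constants.

\begin{proposition}\label{prop:antonov}
There is $c_0>0$ such that
\begin{enumerate}
\item $\norm{V_\perp|_{\cX_0}}^2\le1-c_0$;
\item $\norm{V|_{\cX_\ell}}^2\le1-c_0$ for all $\ell\ge2$;
\item for $\eps=0$, the restriction of $V^*V$ to $\cX_1$ has the eigenvalue $1$ with multiplicity three, and the rest of its spectrum lies in $[0,1-c_0]$.
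\end{enumerate}
Moreover, $V^*V$ converges in norm as $\eps\to0$.
\end{proposition}

\begin{proof}
\textbf{Radial functions.} On a non-circular orbit, $z=\dot s$ solves $\ddot z+\kappa^2z=0$ and has no zero in $(0,T/2)$. Hence $\int\kappa^2|f|^2\le\int|\dot f|^2$ for $f\in H^1_0(0,T/2)$. For radial $\psi$, let $f$ be the primitive of $\psi-\Pi\psi$ along the orbit. Then
\[
\int|\dot f|^2\di t=-\int\bar f\,\dot\psi\di t\le\Bigl(\int|\dot f|^2\di t\Bigr)^{1/2}\Bigl(\int\kappa^{-2}|\dot\psi|^2\di t\Bigr)^{1/2}.
\]
We integrate over all orbits with the weight $p$. Since $\int p\,v_r^2\di v=-\int v_r\,\partial_{v_r}f_0\di v=\rho$, this gives
\[
\norm{V_\perp\psi}^2\le\int\frac{\rho}{\kappa^2}|\nabla\psi|^2\di x\le\max\frac{4\pi\rho}{4\pi\rho+U'}\,\norm\psi^2 .
\]

\textbf{Non-radial functions.} We have $\norm{V\psi}^2=\int\rho_p|\psi|^2$, so Lemma~\ref{lem:steady} gives the convergence of $V^*V$. It therefore suffices to treat $\eps=0$. Differentiating Poisson's equation shows that $h_0=\partial_rU>0$ solves
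\[
-r^{-2}\partial_r(r^2\partial_rh_0)+2r^{-2}h_0=4\pi\rho_ph_0 .
\]
The ground state representation yields
\[
\norm h_1^2-4\pi\int\rho_p|h|^2r^2\di r\ge\int r^2h_0^2\,|\partial_r(h/h_0)|^2\di r,
\]
and the left side vanishes for $h=h_0$. This and compactness prove (3). For $\ell\ge2$, we have $\norm h_\ell^2\ge\norm h_1^2+4\int|h|^2\di r$. Since $\rho_pr^2$ is bounded, (2) follows.
\end{proof}

\section{The Birman--Schwinger operator}\label{sec:BS}

From now until the end of Section~\ref{sec:time}, Assumption~\ref{ass:twist} is in force. For $\ell\ge2$ and $z\notin\R$, we define on $\cX_\ell$
\[
G(z)=V_\perp^*(N-z)^{-1}V_\perp,\qquad G_M(z)=V_\perp^*M(N-z)^{-1}V_\perp .
\]
If $e^{-izt}u$ solves \eqref{eq:u}, then $V^*u$ is an eigenfunction with eigenvalue $1$ of the Birman--Schwinger operator
\[
V_\perp^*(N+M)(N-z)^{-1}V_\perp=V_\perp^*V_\perp+zG(z)+G_M(z).
\]
The first term is controlled by Proposition~\ref{prop:antonov}. We bound the other two up to the real axis.

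\begin{proposition}\label{prop:BS}
For $\ell\ge2$ and $z\notin\R$ with $|\Re z|\le\ell$,
\[
\norm{G(z)}\lesssim\ell^{-1},\qquad\norm{G_M(z)}\lesssim\eps .
\]
\end{proposition}

Fix $C_1$ such that $|\nu_n|\ge2\ell$ on $\cD$ whenever $|j|>C_1\ell$ and $|m|\le\ell$. The remaining modes are handled by two lemmas, in which $\alpha=\min(k-1,1/64)$ and $[\,\cdot\,]_\alpha$ is the H\"older seminorm on $\cD$.

\begin{lemma}\label{lem:W}
Let $\norm h_\ell=1$, $|m|\le\ell$ and $|j|\le C_1\ell$. Then $a_n=p\,LT|W_n|^2$ satisfies
\[
|a_n|\lesssim L^{1/2}\ell^{-1}(1+|j|)^{-1/4},\qquad [a_n]_\alpha\lesssim\ell .
\]
It vanishes at $L=0$ and at $E=E_0$. If $j\neq0$, it also vanishes on the circular orbits.
\end{lemma}

\begin{lemma}\label{lem:pv}
Let $n\ne0$, and let $a\in C^{0,\alpha}(\cD)$ have the vanishing properties stated in Lemma~\ref{lem:W}. Then, for $z\notin\R$ and $0<\delta\le1/2$,
\[
\Bigl|\int_\cD\frac{a\di E\di L}{\nu_n-z}\Bigr|\lesssim\frac1{|n|}\Bigl(\norm a_\infty\log\frac1\delta+[a]_\alpha\delta^\alpha\Bigr).
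\]
\end{lemma}

We derive the proposition from the lemmas before proving them.

\begin{proof}[Proof of Proposition~\ref{prop:BS}]
The norm of an operator is at most twice its numerical radius. It thus suffices to bound \eqref{eq:form} for $\norm h_\ell=1$, with $\Theta_0=0$ and $\Theta_n=(\nu_n-z)^{-1}$ otherwise.

The modes with $|j|>C_1\ell$ have $|\nu_n-z|\ge\ell$, so they contribute at most $\ell^{-1}\norm{V\psi}^2\lesssim\ell^{-1}$. For the others, we apply the lemmas with $\delta=\ell^{-3/\alpha}$. Their contribution is bounded by a constant times
\[
\sum_{n\ne0,\ |j|\le C_1\ell}\frac{c_{\ell m}}{|n|}\Bigl(\frac{\log\ell}{\ell(1+|j|)^{1/4}}+\frac1{\ell^2}\Bigr)
\lesssim\frac{\log\ell}{\ell}\sum_m\frac{c_{\ell m}}{(1+|m|)^{1/4}}+\frac{\log\ell}{\ell^2}.
\]
By \eqref{eq:clm}, this is $O(\ell^{-1})$. For $G_M$, each $a_n$ is multiplied by $\beta m$. By \eqref{eq:beta}, this multiplies all the bounds by $C\eps\ell$.
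\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
The function $H=r^{1/2}h$ satisfies
\[
\norm h_\ell^2=\int\bigl(|r\partial_rH|^2+(\ell+\tfrac12)^2|H|^2\bigr)\frac{\di r}r .
\]
Hence $|H|^2\le\ell^{-1}$ and $\int|H|^2\di r/r\le\ell^{-2}$. Put $e=d/\bar s$, so that $r^2=2\bar s(1+e\cos\vartheta)$ along the orbit. Recall that $\di t$ is comparable to $\di\vartheta$. By \eqref{eq:EQ}, we also have $L\lesssim\bar s$ and $L^2\lesssim s_-$.

\textbf{Eccentric orbits.} For $0<\vartheta<\pi$, we have $1+e\cos\vartheta\ge\frac14\sin^2\vartheta$ and $|\mathrm dr|/r\ge\frac e4\sin\vartheta\di\vartheta$. Therefore
\[
|W_n|\lesssim\bar s^{-1/4}\int_0^\pi\frac{|H|\di\vartheta}{\sqrt{\sin\vartheta}},\qquad\int_0^\pi|H|^2\sin\vartheta\di\vartheta\le\frac4{e\ell^2}.
\]
We use the pointwise bound on $H$ where $\sin\vartheta<\tau$, and Cauchy--Schwarz elsewhere. The first integral is then $\lesssim\ell^{-1/2}\bigl(\tau^{1/2}+(e\ell\tau)^{-1/2}\bigr)$. Taking $\tau=(e\ell)^{-1/2}$ if $e\ell\ge1$, and using only the pointwise bound otherwise, we get
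\begin{equation}\label{eq:W1}
|W_n|^2\lesssim\bar s^{-1/2}\ell^{-1}(1+e\ell)^{-1/2}.
\end{equation}

\textbf{Nearly circular orbits.} Let $e\le1/2$ and $j\ne0$. The number $W_n$ is the $j$-th Fourier coefficient of $h(r)e^{im\tilde\varphi}$, so it is bounded by the total variation of this function divided by $|j|$. With $r_\pm=\sqrt{2s_\pm}$,
\[
\int_{r_-}^{r_+}|\partial_rh|\di r\le(r_-^{-1}-r_+^{-1})^{1/2}\lesssim\bar s^{-1/4}e^{1/2}.
\]
Since $\omega_\varphi$ is the time average of $L/r^2$, we have $|\partial_t\tilde\varphi|\le L(r_-^{-2}-r_+^{-2})\lesssim e$. Finally, $|h|\lesssim\bar s^{-1/4}\ell^{-1/2}$ on the orbit. Altogether,
\begin{equation}\label{eq:W2}
|W_n|^2\lesssim\bar s^{-1/2}\ell^{-1}(1+e\ell)^2j^{-2}.
\end{equation}
Use \eqref{eq:W2} if $e\le1/2$ and $1+e\ell\le|j|^{1/2}$. In all other cases $1+e\ell\gtrsim(1+|j|)^{1/2}$, and we use \eqref{eq:W1}. As $L\bar s^{-1/2}\lesssim L^{1/2}$, the pointwise bound on $a_n$ follows.

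\textbf{H\"older continuity.} Take two points of $\cD$ at distance $\delta\le1$, and suppose first that both have $L\ge\varrho$, where $\varrho\le1$. Both orbits stay in $\{r\ge c\varrho\}$. There the planar function $h(r)e^{im\varphi}$ is $O(\varrho^{-1/2})$, and it is H\"older continuous with exponent $1/2$ and constant $O(\ell\varrho^{-3/2})$.

By Lemma~\ref{lem:freq}, the initial data $r_+$ and $L/r_+$ of the two orbits differ by $O(\varrho^{-3/2}\delta^{1/2})$, and $T$ and $\Phi$ differ by $O(\delta)$. The force is Lipschitz, so the positions at equal values of $\theta$ differ by $O(\varrho^{-3/2}\delta^{1/2})$. The phases $\nu_nt=j\theta+m\Phi\theta/2\pi$ differ by $O(\ell\delta)$. Consequently, the two values of $L|W_n|^2$ differ by $O(\ell\varrho^{-4}\delta^{1/4})$.

Now choose $\varrho=\delta^{1/32}$, which makes this $O(\ell\delta^{1/8})$. If one of the two points has $L<\varrho$, then both values are $O(\varrho^{1/2})=O(\delta^{1/64})$ by \eqref{eq:W1}. Since $pT$ is bounded in $C^{0,\alpha}$, we obtain $[a_n]_\alpha\lesssim\ell$.

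The vanishing at $L=0$ follows from the pointwise bound, and that at $E=E_0$ from the factor $p$. On a circular orbit, $h(r)e^{im\tilde\varphi}$ is constant, so $W_n=0$ for $j\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pv}]
We work on the triangle, with coordinates $(L,L_{\max}(E)-L)$, and absorb the Jacobian into $a$. The function $f=\nu_n/|n|$ is bounded in $C^{1,1/4}$, and $|\nabla f|\ge c$ by \eqref{eq:grad}. Take a smooth partition of unity, subordinate to a bounded number of small squares, such that one of the two partial derivatives of $f$ has modulus at least $c$ on each square.

If $j=0$, then $f=\pm\omega_\varphi$. On squares that meet the side of circular orbits, \eqref{eq:circ} then allows us to choose the derivative parallel to this side.

On each square, we integrate first along the segments in the chosen direction. By our choices, the localized function $a$ vanishes at both ends of almost every segment. With $f$ as the variable, the integral over a segment becomes
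\[
\frac1{|n|}\int_\R\frac{\tilde a(f)\di f}{f-z'},\qquad z'=z/|n| .
\]
Here $\tilde a$ is supported in an interval of bounded length, $\norm{\tilde a}_\infty\lesssim\norm a_\infty$, and $[\tilde a]_\alpha\lesssim\norm a_\infty+[a]_\alpha$ on $\R$.

The region $|f-\Re z'|>\delta$ contributes $O(\norm{\tilde a}_\infty\log(1/\delta))$ to the integral. On the complementary interval we subtract $\tilde a(\Re z')$, and we use that the integral of $(f-z')^{-1}$ over this interval has modulus at most $\pi$. This part is $O(\norm{\tilde a}_\infty+[\tilde a]_\alpha\delta^\alpha)$.
\end{proof}

We also need the following local form of Kato smoothness \cite{Kato}.

\begin{corollary}\label{cor:kato}
For $\ell\ge2$, $\eta>0$ and $f\in\cH_\ell$,
\[
\int_{-\ell}^{\ell}\norm{V_\perp^*(N-\omega-i\eta)^{-1}f}^2\di\omega\lesssim\ell^{-1}\norm f^2 .
\]
\end{corollary}

\begin{proof}
Let $\mathsf T:\cH_\ell\to L^2([-\ell,\ell];\cX_\ell)$ be the operator in question. By the resolvent identity, $\mathsf{TT}^*$ has the kernel
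\[
\frac{G(\omega+i\eta)-G(\omega'-i\eta)}{\omega-\omega'+2i\eta}.
\]
Convolution with $(\omega+2i\eta)^{-1}$ has norm at most $2\pi$ on $L^2(\R;\cX_\ell)$. Hence $\norm{\mathsf{TT}^*}\lesssim\ell^{-1}$ by Proposition~\ref{prop:BS}.
\end{proof}

\section{Bounds for all times}\label{sec:time}

We treat each $\cH_\ell$ separately. By density, we may take initial data in the domain of $N$. By the symmetry $(t,v)\mapsto(-t,-v)$, we may assume $t\ge0$. For a bounded real multiplier $\Theta$, equation \eqref{eq:u} gives
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\ip u{(\Theta-K)u}=-2\Im\ip{\bigl(\Theta(N+M)-N\bigr)u}{Ku}.
\end{equation}
The choice $\Theta=N/(N+M)$ would give a conserved energy, but in general it is neither bounded nor positive. For $\ell\ge2$, we therefore use it only at high frequencies.

\begin{proposition}\label{prop:high}
For $\eps$ small enough, independently of $\ell\ge2$, every solution of \eqref{eq:u} in $\cH_\ell$ with $\Pi u=0$ satisfies $\norm{u(t)}\lesssim\norm{u(0)}$.
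\end{proposition}

\begin{proof}
\textbf{The modified energy.} Let $\varpi=\tau\ell$. By Propositions~\ref{prop:antonov} and~\ref{prop:BS}, we can fix $\tau\in(0,1/3)$, depending only on $\phi$, such that for all small $\eps$
\begin{equation}\label{eq:contraction}
\norm{V_\perp^*V_\perp+zG(z)+G_M(z)}\le1-c_0/2\qquad\text{if }|\Re z|\le3\varpi,\ 0<\Im z\le\varpi .
\end{equation}
Let $\Theta=N/(N+M)$ where $|N|>\varpi$, and $\Theta=1$ elsewhere. Then $\norm{\Theta-1}\lesssim\eps$. So $\mathcal E=\ip u{(\Theta-K)u}$ satisfies
\[
\tfrac12c_0\norm u^2\le\mathcal E\le2\norm u^2 .
\]
Moreover, $\Theta(N+M)-N=M_\varpi:=M\,\mathbf 1_{[-\varpi,\varpi]}(N)$.

Fix $t_1>0$, and put $\psi=V_\perp^*u$ and $\Sigma=\sup_{[0,t_1]}\norm{u(t)}$. The truncated transforms
\[
\hat u(z)=\int_0^{t_1}e^{izt}u(t)\di t,\qquad\hat\psi(z)=V_\perp^*\hat u(z)
\]
are entire functions, and
\begin{equation}\label{eq:hat}
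(N-z)\hat u=(N+M)V_\perp\hat\psi+q(z),\qquad q(z)=i\bigl(e^{izt_1}u(t_1)-u(0)\bigr).
\end{equation}
By \eqref{eq:energy} and Plancherel's theorem,
\begin{equation}\label{eq:flux}
\mathcal E(t_1)-\mathcal E(0)=-\frac1\pi\int_\R\Im\ip{M_\varpi\hat u(\omega)}{V_\perp\hat\psi(\omega)}\di\omega .
\end{equation}
We split this integral with a smooth cutoff $\chi(\omega/\varpi)$, where $0\le\chi\le1$, $\chi=1$ on $[-2,2]$, and $\chi=0$ outside $[-3,3]$.

\textbf{Low frequencies.} Let $z=\omega+i\eta$ with $|\omega|\le3\varpi$ and $0<\eta\le\varpi$. From \eqref{eq:hat},
\[
\hat\psi=\bigl(V_\perp^*V_\perp+zG(z)+G_M(z)\bigr)\hat\psi+V_\perp^*(N-z)^{-1}q(z).
\]
We use \eqref{eq:contraction}, and apply Corollary~\ref{cor:kato} to $u(0)$ and $u(t_1)$. This gives
\begin{equation}\label{eq:low}
\int_{-3\varpi}^{3\varpi}\norm{\hat\psi(\omega+i\eta)}^2\di\omega\lesssim\ell^{-1}\Sigma^2 .
\end{equation}
Again from \eqref{eq:hat},
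\begin{equation}\label{eq:two}
\begin{split}
\ip{M_\varpi\hat u}{V_\perp\hat\psi}={}&\ip{M_\varpi(N+M)(N-z)^{-1}V_\perp\hat\psi}{V_\perp\hat\psi}\\
&+\ip{V_\perp^*(N-z)^{-1}M_\varpi q}{\hat\psi}.
\end{split}
\end{equation}
The operator $M_\varpi(N+M)$ is self-adjoint, commutes with $N$, and has norm $O(\eps\ell^2)$. The imaginary part of the first term is therefore bounded by a constant times
\[
\eps\ell^2\,\eta\,\norm{(N-z)^{-1}V_\perp\hat\psi}^2=\eps\ell^2\,\bigl|\Im\ip{\hat\psi}{G(z)\hat\psi}\bigr|\lesssim\eps\ell\,\norm{\hat\psi}^2 .
\]
By \eqref{eq:low}, its integral over $|\omega|\le3\varpi$ is $O(\eps\Sigma^2)$. For the second term, we use Corollary~\ref{cor:kato}, \eqref{eq:low} and $\norm{M_\varpi}\lesssim\eps\ell$. Its integral is $O(\eps\ell\cdot\ell^{-1/2}\Sigma\cdot\ell^{-1/2}\Sigma)$. Letting $\eta\to0$, we see that the low frequencies contribute $O(\eps\Sigma^2)$ to \eqref{eq:flux}.

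\textbf{High frequencies.} For real $\omega$ with $|\omega|\ge2\varpi$, the operator $N-\omega$ is invertible on $\{|N|\le\varpi\}$. So \eqref{eq:two} holds with $z=\omega$, and its first term is real. Only the second term contributes to \eqref{eq:flux}.

For $f\in\{u(0),u(t_1)\}$, define an $\cH$-valued function $k_f(t)$ by
\[
\hat k_f(\omega)=\bigl(1-\chi(\omega/\varpi)\bigr)(N-\omega)^{-1}M_\varpi f .
\]
Then $\norm{\hat k_f}_{L^2}\lesssim\eps\ell\varpi^{-1/2}\Sigma$ and $\norm{\partial_\omega\hat k_f}_{L^2}\lesssim\eps\ell\varpi^{-3/2}\Sigma$. It follows that
\[
\norm{k_f}_{L^1}\lesssim\norm{k_f}_{L^2}^{1/2}\norm{t\,k_f}_{L^2}^{1/2}\lesssim\eps\ell\varpi^{-1}\Sigma\lesssim\eps\Sigma .
\]
By Plancherel's theorem, the high frequency contribution is a sum of two constant multiples of integrals
\[
\int_0^{t_1}\ip{k_f(t-t_0)}{V_\perp\psi(t)}\di t,\qquad t_0\in\{0,t_1\}.
\]
Since $\norm{V_\perp\psi(t)}\le\Sigma$, it is $O(\eps\Sigma^2)$.

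\textbf{Conclusion.} We have shown that $\frac12c_0\norm{u(t_1)}^2\le2\norm{u(0)}^2+C\eps\Sigma^2$ for every $t_1$. As $\Sigma$ is nondecreasing in $t_1$, we may replace $\norm{u(t_1)}$ by $\Sigma$ on the left. For small $\eps$, the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Suppose first that $\Pi u=0$. The degrees $\ell\ge2$ are covered by Proposition~\ref{prop:high}.

\textbf{Degree zero.} Here $M=0$, so $\ip u{(1-K)u}$ is conserved. By Proposition~\ref{prop:antonov}(1), it lies between $c_0\norm u^2$ and $\norm u^2$.

\textbf{Degree one.} Let $\Theta_n=\nu_n/(\nu_n+\beta m)$ for $m=\pm1$, and $\Theta_n=1$ for $m=0$. By \eqref{eq:gap}, $\norm{\Theta-1}\lesssim\eps$. Also $\Theta(N+M)=N$, so $\ip u{(\Theta-K)u}$ is conserved.

The three translation modes $u_i=\partial_{x_i}f_0/\sqrt p=(\cL+\beta\cJ)(\sqrt p\,v_i)$ satisfy
\[
\Theta u_i=\cL(\sqrt p\,v_i)=-\sqrt p\,\partial_{x_i}U=Ku_i .
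\]
So $1$ is an eigenvalue of $\Theta^{-1/2}K\Theta^{-1/2}$ with multiplicity at least three. This operator has the same nonzero eigenvalues as $V^*\Theta^{-1}V$, which converges in norm to the isotropic $V^*V$. By Proposition~\ref{prop:antonov}(3), for small $\eps$ it has only three eigenvalues above $1-c_0/2$, and these must equal $1$. Hence
\[
\ip u{(\Theta-K)u}\ge c\operatorname{dist}\bigl(u,\operatorname{span}\{u_1,u_2,u_3\}\bigr)^2 .
\]

Summing over $\ell$, we find vectors $b(t)$ with $\norm{g(t)-b(t)\cdot\nabla_xf_0}_*\lesssim\norm{g(0)}_*$. Equation \eqref{eq:lin} conserves $\int vg$, and $\frac{\mathrm d}{\mathrm dt}\int xg=\int vg$. Testing the last estimate against $x$ therefore gives $|b(t)-ta|\lesssim\norm{g(0)}_*$. This proves (1).

For general data, $(1-\Pi)u$ solves \eqref{eq:u} with the constant source $-(N+M)K\Pi u(0)$. This source is admissible and has norm $O(\norm{u(0)})$. Thus (2) follows from (1) and Duhamel's formula.
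\end{proof}

\section{The twist condition for polytropes}\label{sec:poly}

In this section we prove Theorem~\ref{thm:twist}, so $\eps=0$. By \eqref{eq:derivs},
\begin{equation}\label{eq:disc}
\partial_ET\,\partial_L\Phi+(\partial_LT)^2=16\bigl(L^2\Lambda[1]^2-4\Lambda[s]\Lambda[w]\bigr).
\end{equation}
The bracket is the discriminant of the polynomial $\mathcal Q(\tau)=\Lambda[s]-\tau L\Lambda[1]+\tau^2\Lambda[w]$. We show that its leading coefficient is negative and that it takes a positive value.

\begin{proposition}\label{prop:neg}
If \eqref{eq:iota} holds, then $\Lambda[w]<0$ on $\cD$.
\end{proposition}

\begin{lemma}\label{lem:pos}
In the interior of $\cD$, we have $\mathcal Q(2s_-/L)\ge c$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Proposition~\ref{prop:neg} says that $\partial_L\Phi>0$. With $\tau=2s_-/L$,
\[
L^2\Lambda[1]^2-4\Lambda[s]\Lambda[w]=\bigl(L\Lambda[1]-2\tau\Lambda[w]\bigr)^2-4\Lambda[w]\mathcal Q(\tau)\ge4c\,|\Lambda[w]|
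\]
in the interior of $\cD$. By continuity, \eqref{eq:disc} is positive on all of $\cD$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Fix an orbit $(E,Q)$, and write $P_{\tilde Q}=P+Q-\tilde Q$. If $h=\tilde hP$ with $\tilde h$ continuous, then
\[
I_h(E,\tilde Q)=\int\tilde h\sqrt{P_{\tilde Q}}\di s+(\tilde Q-Q)I_{\tilde h}(E,\tilde Q).
\]
Differentiating at $\tilde Q=Q$ gives
\begin{equation}\label{eq:vanish}
\Lambda[h]=-\frac12\int_{s_-}^{s_+}hP^{-3/2}\di s\qquad\text{if }h(s_\pm)=0 .
\end{equation}
For an affine function $q$, integration by parts gives $I_{qP'}(E,\tilde Q)=-2q'\int\sqrt{P_{\tilde Q}}\di s$. Hence $\Lambda[qP']=-q'I_1$. Since $\Lambda[P]=-I_1/2$, we get $\Lambda[qP'-2q'P]=0$.

Now take $\tau=2s_-/L$ and
\[
h=s-2s_-+\tau^2w-qP'+2q'P,\qquad q(s)=-\frac{s-s_-}{s_+D(s_+)} .
\]
Then $\Lambda[h]=\mathcal Q(\tau)$. From $4s_\pm w(s_\pm)=Q$ and $P'(s_+)=-2dD(s_+)$, we find $h(s_\pm)=0$. Furthermore,
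\[
h''=\tau^2w''-qP''' .
\]
We have $w''=-U''\ge c$. Since the density is decreasing, also $P'''=-2(4\pi\rho'+U'')\ge c$. By \eqref{eq:EQ}, $\tau^2\ge c\,s_-/s_+$. Altogether, $h''\ge c\,s/s_+$ on $[s_-,s_+]$. The maximum principle gives
\[
-h\ge c\,(s-s_-)(s_+-s)\frac{s+s_-+s_+}{6s_+}\ge\frac c6(s-s_-)(s_+-s).
\]
By \eqref{eq:vanish}, $\Lambda[h]\gtrsim\int_0^\pi D^{-3/2}\di\vartheta\ge c$.
\end{proof}

To prove Proposition~\ref{prop:neg}, we fix $E\in(0,E_0]$ and work on the range of radii where $w>0$. Define
\[
\Gamma=4sw=P+Q,\qquad X=\int_0^sw,\qquad Z=-\partial_X^2\Gamma .
\]
Then $I_w=\int(\Gamma-Q)^{-1/2}\di X$ is the period function of a one-dimensional oscillator. By a criterion of Schaaf \cite{Schaaf}, it would be monotone if $Z^{-2/3}$ were concave in $X$. This concavity fails for the more concentrated polytropes. We show that it holds wherever $Z$ is nondecreasing, and that this is enough.

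From now on, a dot denotes $r\partial_r$. With $\mathsf m(r)=r^2\partial_rU$ the enclosed mass, we use the homology variables
\[
\mu=\frac{\dot{\mathsf m}}{\mathsf m},\quad\delta=3-\mu,\quad\gamma=-\frac{\dot\rho}\rho,\quad b=\gamma-\delta,\quad\alpha=\frac{\dot U}w,\quad B=\mu-1+\alpha .
\]
Since $\rho$ is decreasing, $0<\mu<3$. Direct differentiation gives
\begin{equation}\label{eq:homology}
\dot\mu=-\mu b,\qquad\dot\alpha=\alpha B,\qquad\dot\gamma=\gamma(\mu-1+\gamma\iota'),\qquad\dot\Gamma=(2-\alpha)\Gamma,\qquad\dot X=\Gamma/2 .
\end{equation}
In particular $\partial_X\Gamma=2(2-\alpha)$ and $Z=4\alpha B/\Gamma$.

\begin{lemma}\label{lem:schaaf}
Assume \eqref{eq:iota}. Then $B>0$, so $Z>0$. The functions
\[
z=\dot Z/Z,\qquad S=\dot z-\tfrac23z^2-(2-\alpha)z
\]
have the following properties:
\begin{enumerate}
\item $S>0$ wherever $z\ge0$;
\item $z>0$ at the point where $\alpha=2$.
\end{enumerate}
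\end{lemma}

\begin{proof}
\textbf{Basic inequalities.} As $w\le y$, condition \eqref{eq:iota} gives $\alpha\ge\dot U/y=\gamma\iota/y\ge\gamma\iota'\ge\gamma/5$. Hence
\begin{equation}\label{eq:gammadot}
\gamma(\mu-1+\gamma/5)\le\dot\gamma\le\gamma B .
\end{equation}
For $f=\gamma-5\delta/3$, the first inequality and $\dot\delta=\mu b$ yield $\dot f\ge f(\gamma/5-\mu)$. So $f\,\mathsf m\,\rho^{1/5}$ is nondecreasing, and it vanishes at $r=0$. Therefore $f\ge0$, which gives
\begin{equation}\label{eq:b}
b\ge\tfrac23\delta>0,\qquad B\ge\mu-1+\tfrac15\gamma\ge\tfrac23\mu>0 .
\end{equation}
In particular $\mu$ is decreasing, and $\alpha$ increases from $0$ to $\infty$.

\textbf{Proof of (1).} Using \eqref{eq:homology} and $\dot B=\dot\mu+\alpha B$, we find
\begin{align*}
z&=3B-2\mu+\dot\mu/B,\\
S&=\tfrac23\mu\delta-3\dot\mu+\frac{\ddot\mu+(8\mu/3-2)\dot\mu}B-\frac{5\dot\mu^2}{3B^2}.
\end{align*}
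Insert $\dot\mu=-\mu b$ and $\ddot\mu=\mu(b^2+\mu b-\dot\gamma)$, and put $\tau=b/B>0$. With $\dot\gamma\le\gamma B$, we obtain
\begin{align*}
\frac{3S}\mu&=2\delta+9b-\frac{3\dot\gamma}B+\tau(3b+6-5\mu)-5\mu\tau^2\\
&\ge(6+3\tau)b+(2\tau-1)\delta-\mu\tau(3+5\tau).
\end{align*}
The condition $z\ge0$ reads $3b\ge\mu\tau(2+\tau)$. If $\tau\ge1/2$, we drop the term with $\delta$ and get
\[
3S/\mu\ge\mu\tau\bigl((2+\tau)^2-3-5\tau\bigr)=\mu\tau(\tau^2-\tau+1)>0 .
\]
If $\tau<1/2$, we use $\delta\le3b/2$ from \eqref{eq:b} and get
\[
3S/\mu\ge(\tfrac92+6\tau)b-\mu\tau(3+5\tau)\ge\mu\tau(2\tau^2+\tfrac12\tau)>0 .
\]

\textbf{Proof of (2).} Where $\alpha=2$, we have $B=1+\mu$, and $z>0$ is equivalent to $\gamma<7+3/\mu$. If $\mu<1$ at this point, the claim follows from $\gamma\le5\alpha=10$.

Otherwise $\mu\ge1$ and $B\le1+\mu\le2\mu$ at all smaller radii. A Taylor expansion shows that $\gamma/\delta\to5/3$ as $r\to0$. At a first radius where $\gamma=4\delta$, we would have
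\[
\dot\gamma\le\gamma B\le8\mu\delta<12\mu\delta=4\dot\delta,
\]
which is impossible. Hence $\gamma<4\delta\le8<7+3/\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neg}]
The function $\Gamma$ is strictly concave in $X$, with its maximum $\Gamma_{\max}$ where $\alpha=2$. Write $\Gamma=\Gamma_{\max}-\xi^2$, with $\xi$ increasing in $X$, and let $a=\partial_\xi X>0$. With $\xi_0=(\Gamma_{\max}-Q)^{1/2}$, we have $I_w=\int_{-\pi/2}^{\pi/2}a(\xi_0\sin\vartheta)\di\vartheta$. Denoting derivatives by subscripts,
\begin{equation}\label{eq:Lw}
\Lambda[w]=\frac1{2\xi_0}\int_0^{\pi/2}\bigl(a_\xi(\xi_0\sin\vartheta)-a_\xi(-\xi_0\sin\vartheta)\bigr)\sin\vartheta\di\vartheta .
\end{equation}

\textbf{The sign of the integrand.} Inside the support, $\rho$ is $C^3$ and $\Gamma$ is $C^5$, so $a$ is $C^3$. Differentiating $\Gamma_Xa=-2\xi$ gives $Za^3+2\xi a_\xi=2a$. Put $R=a_{\xi\xi}/(Za^2)$, and note that $(\log Z)_X=2z/\Gamma$. Two more differentiations give
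\begin{gather}
2\xi R=-2za^2/\Gamma-3a_\xi,\label{eq:R1}\\
2\xi R_\xi+\Bigl(2+3Za^2-\frac{8za\xi}{3\Gamma}\Bigr)R=-\frac{4a^3}{\Gamma^2}S.\label{eq:R2}
\end{gather}

At a zero of $z$, we have $\dot z=S>0$ by Lemma~\ref{lem:schaaf}(1). So the set $J=\{z\ge0\}$ is an interval that extends to the outer end of the range of $\xi$. By Lemma~\ref{lem:schaaf}(2), it contains $\xi=0$ in its interior.

At $\xi=0$, \eqref{eq:R1} and \eqref{eq:R2} give $a_\xi(0)<0$ and $R(0)<0$. At any zero of $R$ in $J$, \eqref{eq:R2} gives $\xi R_\xi<0$. This cannot happen at the first zero on either side of the origin. Hence $R<0$ on $J$.

Outside $J$, we have $\xi<0$ and $z<0$. There \eqref{eq:R1} shows that $R<0$ whenever $a_\xi<0$. Thus, on the whole range of $\xi$,
\[
a_\xi<0\quad\Longrightarrow\quad a_{\xi\xi}<0 .
\]
Once $a_\xi$ is negative, it therefore decreases strictly from there on. Since $a_\xi(0)<0$, we conclude that
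\[
a_\xi(\xi)<a_\xi(0)<a_\xi(-\xi)\qquad\text{for }0<\xi<\Gamma_{\max}^{1/2}.
\]
By \eqref{eq:Lw}, $\Lambda[w]<0$ for $0<Q<\Gamma_{\max}$.

\textbf{The boundary of $\cD$.} Recall that $\Lambda[w]$ is continuous on $\cD$. As $Q\to0$, Fatou's lemma in \eqref{eq:Lw} gives $\Lambda[w]<0$ on the radial orbits. On the circular orbits, $\Lambda[w]=\frac\pi4a_{\xi\xi}(0)<0$.

Only the vertex $E=0$ remains, and we approach it along circular orbits. At $\xi=0$, we have $s_\xi=1/\kappa$ and $s_{\xi\xi}=P'''/(6\kappa^4)$, while $s_{\xi\xi\xi}$ is bounded. Moreover,
\[
a_{\xi\xi}=w''s_\xi^3+3w's_\xi s_{\xi\xi}+w\,s_{\xi\xi\xi}.
\]
In the limit, $w\to0$, $P'''\to-12U''(0)$ and $\kappa^2\to4U'(0)$. Hence at the vertex
\[
\Lambda[w]=\frac{\pi\,U''(0)}{8\,\kappa(0)^3}<0 .\qedhere
\]
\end{proof}

\end{document}
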